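\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\title{Cell decomposition from one variable:\\
$p$-minimal structures have $p$-minimal theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an expansion of a $p$-adically closed field in which every
definable subset of the line is semialgebraic. We prove that all
elementarily equivalent structures have the same property. This is the
$p$-adic counterpart of the theorem of Knight, Pillay and Steinhorn on
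o-minimal structures. We prove the corresponding result for $Z$-groups
as well, which answers a question of Cluckers. It follows that Denef's
cell decomposition holds in every such field with definable Skolem
functions. For subanalytic sets this gives a proof without rigid
analysis.
\end{abstract}

\section{Introduction}

Let $K$ be a $p$-adically closed field, for example a finite extension
of $\Q_p$, and let $\cL$ be an expansion of the language of rings. As in
\cite{C}, the structure $(K,\cL)$ is called \emph{$p$-minimal} if every
definable subset of $K$ is semialgebraic. The theory
$\mathrm{Th}(K,\cL)$ is called $p$-minimal if all its models are. The
second condition says that the complexity of a subset of $K$ stays
bounded when the set moves in a definable family.

For ordered structures the two conditions coincide, by the theorem of
Knight, Pillay and Steinhorn \cite{KPS}, \cite{PS} on which o-minimality
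is founded. Such a statement is not formal: it fails for weakly o-minimal
structures \cite{MMS}. When Haskell and Macpherson \cite{HM} introduced
P-minimal fields, they put the stronger condition into the definition,
and the theory built since then depends on it through compactness
arguments. To our knowledge it has remained open whether the weaker
condition suffices, even for $K=\Q_p$ (see \cite{DH} for the two notions).

The subanalytic case shows what is at stake. Denef and van den Dries
\cite{DvdD} proved that subanalytic subsets of $\Q_p$ are semialgebraic.
The extension to all models was obtained a decade later by van den Dries,
Haskell and Macpherson \cite{vdDHM}, using rigid analysis. Their work is
the basis of the analytic cell decomposition theorem of Cluckers
\cite[Ch.~5]{C}. We show that the second step is automatic.

\begin{theorem}\label{thm:main}
If $(K,\cL)$ is $p$-minimal, then $\mathrm{Th}(K,\cL)$ is $p$-minimal.
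\end{theorem}

The same question for the value group is raised in \cite[\S1.5]{C} and
\cite{CPres}. For the group $\Z$ it was settled by Michaux and Villemaire
\cite{MV}. We settle it in general.

\begin{theorem}\label{thm:pres}
Consider an expansion of a $Z$-group $G$ in which every definable subset
of $G$ is a Presburger set. Then every definable subset of $G^n$ is a
Presburger set, for all $n$.
\end{theorem}

Theorem \ref{thm:main} is derived from the following description of
definable sets. We write $\Gamma$ for the value group and $B(x,\gamma)$
for the ball $\{y\in K\mid v(y-x)\geq\gamma\}$.

\begin{theorem}[Uniform preparation]\label{thm:prep}
Let $(K,\cL)$ be $p$-minimal and let $X\subset K^n\times K\times\Gamma^k$
be definable, with fibers $X_{s,x}\subset\Gamma^k$.
\begin{itemize}
\item[(i)] There are $b,N\in\N$ such that for each $s\in K^n$ there is a
set $C\subset K$ of at most $b$ points with the following property:
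whenever $B(x,\gamma)\cap C=\emptyset$, one has $X_{s,x'}=X_{s,x}$ for
all $x'\in B(x,\gamma+N)$.
\item[(ii)] All the sets $X_{s,x}$ are defined by a single Presburger
formula, with varying parameters.
\end{itemize}
\end{theorem}

\begin{cor}[Cell decomposition]\label{cor:cell}
Let $(K,\cL)$ be $p$-minimal with definable Skolem functions. Let
$X\subset K^{n+1}$ and $f_1,\ldots,f_r:X\to K$ be definable. Then $X$ is
a finite disjoint union of sets
\[
\{(s,x)\mid s\in D,\ v(\alpha(s))\,\square_1\,v(x-c(s))\,\square_2\,
v(\beta(s)),\ x-c(s)\in\lambda P_m\}
\]
on each of which
\[
v(f_j(s,x))=v(\delta_j(s))+\frac{a_j}{m}\,
v\Big(\frac{x-c(s)}{\lambda}\Big),\qquad j=1,\ldots,r.
\]
Here $D$ and the functions $\alpha,\beta,c,\delta_j$ are definable,
$\lambda\in K$, $a_j\in\Z$, and each $\square_i$ is $\leq$ or no
condition. The last term is omitted if $\lambda=0$.
\end{cor}

For $p$-minimal \emph{theories}, results of this form are known
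\cite{Mou}, \cite{CL}, \cite{DH}, \cite{CD}. What is new is that the
hypothesis concerns only the line of a single model.

The o-minimal proof uses connectedness, which is not available here. We
attach to a subset of $K$ the tree of balls that meet both the set and
its complement, and we bound the number of levels at which this tree
essentially branches. If $\Gamma\neq\Z$, this is done by overspill and
induction, starting from Theorem \ref{thm:pres}. If $\Gamma=\Z$ there is
no overspill, and we count instead. Definable functions on $\N$ grow
linearly, so a definable family shows only exponentially many patterns at
a given resolution. We prove that a family of unbounded complexity would
have to show more.

\subsection*{Terminology and notation}
Definable means definable with parameters. A $Z$-group is an ordered
group elementarily equivalent to $\Z$. It contains $\Z$ as a convex
subgroup, whose elements we call \emph{standard}. A
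\emph{$d$-progression}, for an integer $d\geq1$, is the intersection of
an interval, possibly unbounded, with a congruence class modulo $d$. On
tuples, $|\cdot|$ is the maximum of the absolute values. A family of
subsets of $\Gamma^k$ is \emph{uniformly Presburger} if one Presburger
formula defines all its members, with varying parameters.

We write $R$ for the valuation ring of $K$, $\pi$ for a uniformizer, $q$
for the size of the residue field, and $P_m$ for the group of $m$-th
powers in $K^\times$. A subset of $K^n\times\Gamma^k$ is definable if its
inverse image under $v$ is.

The \emph{level} of $B(x,\gamma)$ is $\gamma$. A ball $B'\subset B$ lies
\emph{$\nu$ levels below} $B$ if its level exceeds that of $B$ by $\nu$.
The $q$ balls one level below $B$ are its \emph{children}. A \emph{tree}
is a set of balls which contains, with each ball, all larger balls. A
ball with at least two children in a tree is \emph{branching}, and its
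level is a \emph{branching level} of the tree. For a tree $\cT$ and
$\nu\geq0$ we put
\[
\cT[\nu]=\{B\mid\text{some ball $\nu$ levels below $B$ belongs to }\cT\}.
\]
This is a subtree of $\cT$, decreasing in $\nu$, and nonempty if $\cT$
is. For $X\subset K\times\Gamma^k$, a ball is \emph{mixed} if
$x\mapsto X_x$ is not constant on it. The mixed balls form a tree
$\cM(X)$. If $k=0$, these are the balls which meet both $X$ and its
complement.

\section{Preliminary and well-known results}

We use quantifier elimination and cell decomposition for Presburger sets
\cite[Ch.~1]{C}. In particular, if $Y\subset G^l\times G$ is Presburger,
there are $b,d\in\N$ such that each fiber of $Y$ is a union of at most
$b$ $d$-progressions. If $G\neq\Z$, an infinite Presburger subset of $G$
contains a set $\gamma+d\Z$ with $\gamma$ nonstandard.

\begin{proposition}\label{prop:known}
Consider an expansion of a $Z$-group $G$ in which all definable subsets
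of $G$ are Presburger.
\begin{itemize}
\item[(i)] {\rm\cite{MV}} If $G=\Z$, all definable subsets of $\Z^n$ are
Presburger.
\item[(ii)] {\rm\cite{PW}, \cite{BVW}; see \cite[\S1.5]{C}.} Every
definable function $G\to G$ is piecewise linear. That is, $G$ is a finite
union of progressions on each of which the function has the form
$x\mapsto a(x-c)/d+\gamma$, with $a,c,d\in\Z$ and $\gamma\in G$.
\end{itemize}
\end{proposition}

In such a structure a nonempty definable subset of $G$ which is bounded
above has a maximum. Order $G$ by absolute value, with $x$ before $-x$
for $x>0$, and order $G^k$ lexicographically. Then every nonempty
definable subset of $G^k$ has a least element. Hence elements of $G^k$
can be chosen definably.

By Denef's cell decomposition \cite{D}, a semialgebraic subset of $K$ is
a finite union of points and of sets given by bounds on $v(x-c)$ and a
condition $x-c\in\lambda P_m$. Such a set is finite if it has empty
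interior, and the valuations of its nonzero elements form a Presburger
set. So, if $(K,\cL)$ is $p$-minimal, the above applies to the structure
induced on $\Gamma$. Since $1+\pi^NR\subset P_m$ for large $N$, we also
have the following.

\begin{lemma}\label{lem:semialg}
For semialgebraic $Z\subset K$ there are a finite set $C\subset K$ and
$N\in\N$ such that every ball of $\cM(Z)[N]$ meets $C$.
\end{lemma}

In the rest of this section $(K,\cL)$ is $p$-minimal.

\begin{lemma}\label{lem:tree}
Let $\cT$ be a tree with at most $b$ branching levels.
\begin{itemize}
\item[(i)] A family of pairwise disjoint balls of $\cT$ has at most $q^b$
members.
\item[(ii)] If $\cT$ is definable, there is a set of at most $q^b$ points
which meets every ball of $\cT$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The smallest ball containing a finite family of at least two disjoint
members is branching. Pass to its children and use induction on $b$.

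(ii) Let $C$ consist of one point in each minimal ball of $\cT$, and of
the points $x$ such that all balls around $x$ are in $\cT$. By (i), $C$
has at most $q^b$ elements. Let $B\in\cT$. If the balls of $\cT$ inside
$B$ have bounded level, then one of them has maximal level and is thus a
minimal ball. Otherwise, by (i) and the finiteness of the set of
branching levels, there is a definable decreasing chain of balls
$B_\gamma\subset B$ in $\cT$, one for each level $\gamma\geq\gamma_0$.
Every $B_\gamma$ is mixed for the definable set
$\bigcup_{\gamma\text{ even}}(B_\gamma\setminus B_{\gamma+1})$. By Lemma
\ref{lem:semialg}, all $B_\gamma$ meet a fixed finite set. So they have a
common point, and it lies in $C$.
\end{proof}

\begin{lemma}\label{lem:code}
Let $X\subset K\times\Gamma^k$ be definable and let $\cS\subset\cM(X)$ be
a definable set of pairwise disjoint balls. There is a definable subset
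$Z$ of $\bigcup\cS$ with $\cS\subset\cM(Z)$. It is defined uniformly in
the parameters of $X$ and $\cS$.
\end{lemma}

\begin{proof}
For $B\in\cS$, choose definably $\gamma(B)\in\Gamma^k$ such that $B$ is
mixed for $\{x\mid\gamma(B)\in X_x\}$. Put
$Z=\bigcup_{B\in\cS}\{x\in B\mid\gamma(B)\in X_x\}$.
\end{proof}

\section{Expansions of $Z$-groups}

In this section we prove Theorem \ref{thm:pres}. By Proposition
\ref{prop:known}(i) we may suppose that $G\neq\Z$.

\begin{lemma}\label{lem:trace}
If $X\subset G^n$ is definable, then $X\cap\Z^n$ is a Presburger subset
of $\Z^n$.
\end{lemma}

\begin{proof}
Call sets of the form $X\cap\Z^n$ traces. They include the Presburger
sets of $\Z$ and are closed under Boolean operations, products and
permutations of coordinates. Traces in one variable are Presburger. By
Proposition \ref{prop:known}(i), it suffices to show that a projection of
a trace is a trace.

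Let $Y\subset G^n\times G$ be definable, and define partial functions
\[
h(x)=\min\{|y|\mid(x,y)\in Y\},\qquad r(y)=\min\{|x|\mid h(x)=y\}.
\]
For standard $\rho$, only finitely many $y$ satisfy $r(y)\leq\rho$. By
Proposition \ref{prop:known}(ii) there are $d\in\N$ and $\omega>\Z$ such
that, for $\Z<y\leq\omega$, the function $r$ is either undefined or
linear on $y+d\Z$. A linear function on $y+d\Z$ is at most its value at
$y$ infinitely often. Hence $r(y)$ is not standard for any such $y$. It
follows that for $x\in\Z^n$ the value $h(x)$, if defined, is either
standard or larger than $\omega$. So the projection of $Y\cap\Z^{n+1}$ is
the trace of $\{x\mid h(x)\leq\omega\}$.
\end{proof}

Fix a definable set $X\subset G^n$, and write $Q(a,k)$ for the box
$\{x\in G^n\mid|x-a|\leq k\}$. A nonzero $w\in G^n$ is a \emph{period on}
a box if $x\in X\Leftrightarrow x+w\in X$ for all $x$ in that box. Let
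$E_{N,k}$ be the set of $a\in G^n$ such that there is no period $w$ on
$Q(a,k)$ with $|w|\leq N$.

\begin{lemma}\label{lem:period}
There is $N\in\N$ such that $E_{N,k}$ is finite for all $k\in\N$.
\end{lemma}

\begin{proof}
Suppose not. Call $(a,k,w)$, with $k\geq 0$, a \emph{witness} for
$N\in G$ if $a\in E_{N,k}$ and $w$ is a period on $Q(a,k+|w|)$. This is a
definable condition.

We first show that each standard $N$ has a witness with $k$ and $w$
standard. Take $k\in\N$ with $E_{N,k}$ infinite. Some coordinate
projection of $E_{N,k}$ is infinite, and it has a piecewise linear
section. So $E_{N,k}$ contains $a+\Z u$ for some $a\in G^n$ and some
nonzero $u\in\Z^n$. By Lemma \ref{lem:trace}, the set $(X-a)\cap\Z^n$ is
a Boolean combination of linear inequalities and of congruences modulo
some $M$. Put $w=Mu$. For large $j\in\N$, each inequality is either
invariant under $w$ or has constant truth value on $Q(ju,k+2|w|)$. Thus
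$(a+ju,k,w)$ is a witness.

Now choose witnesses definably in $N$, with $k+|w|$ minimal. They are
piecewise linear in $N$, and $k,w$ are standard when $N$ is. After
translating $X$, we find an infinite progression $N(m)=N_0+dm$, $m\in\N$,
with witnesses $a(m),k(m),w(m)$ which are integer valued affine functions
of $m$. Write $w(m)=w_0+mw_1$. Since $w(m)$ is a period on
$Q(a(m),k(m))$, we have $|w(m)|>N(m)$. Hence $w_1\neq0$.

Write $Y=X\cap\Z^n$ as a Boolean combination of congruences modulo some
$M$ and of inequalities $\ell_i(x)\geq c_i$, with linear forms $\ell_i$.
Put $u=Mw_1$ and
\[
D=\{z\in\Z^n\mid\text{exactly one of $z$, $z+u$ lies in }Y\}.
\]
There is a constant $C$ such that each $z\in D$ satisfies
$|\ell_i(z)|\leq C$ for some $i$ with $\ell_i(w_1)\neq0$.

Once $N(m)\geq|u|$, the box $Q(a(m),k(m))$ contains a point $z(m)\in D$.
Since $D$ is Presburger, we may take $z(m)=z_0+mz_1$, with $z_1\in\Q^n$,
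for $m$ in an infinite progression $I$. Fix a small $\varepsilon>0$. If
$m,m'\in I$, $m$ is large and $m\leq m'\leq(1+\varepsilon)m$, then
$z(m')$ and $z(m')+u$ both lie in $Q(a(m),k(m)+|w(m)|)$. Hence
$z(m')+w(m)\in D$, and so
\[
|m'\ell_i(z_1)+m\,\ell_i(w_1)|\leq C'
\]
for some $i$ with $\ell_i(w_1)\neq0$, where $C'$ is a constant. For fixed
large $m$, each such $i$ allows a bounded number of values of $m'$, and
none if $\ell_i(z_1)=0$. But the number of admissible $m'$ tends to
infinity with $m$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pres}]
We use induction on $n$. Identify sets with $\mathbb F_2$-valued
functions, and put $(\Delta_uX)(x)=X(x)+X(x+u)$ for $u\in\Z^n$. These
operators commute. With $N$ as in Lemma \ref{lem:period}, the set
\[
\Big(\prod_{0<|u|\leq N}\Delta_u\Big)X
\]
is contained in $E_{N,k}$ for $k=\sum_{0<|u|\leq N}|u|$. So it is finite.
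It therefore suffices to show that a definable set $X$ is Presburger as
soon as $\Delta_uX$ is, for some nonzero $u\in\Z^n$.

After a change of coordinates in $\mathrm{GL}_n(\Z)$, we may suppose that
$u$ is a positive multiple of the last basis vector $e_n$. By Presburger
cell decomposition there is $M\geq1$ such that the fibers of
$\Delta_{Mu}\Delta_uX$ over $G^{n-1}$ have bounded finite size. Over
$\mathbb F_2$ we have
\[
1+T^{2M}=(1+T+\cdots+T^{M-1})(1+T^M)(1+T).
\]
So $D=\Delta_{2Mu}X$ is also Presburger, with fibers of bounded finite
size. Write $2Mu=he_n$.

Let $0\leq r<h$. On $\{x'\}\times(r+hG)$, the function $X$ is constant
between consecutive points of $D$, because there is no first place where
it could change. So its value at $(x',x_n)$ is determined by its value at
$(x',r)$ and by the parity of the number of points of $D$ in between. The
sections $x_n=r$ of $X$ are Presburger by induction. Hence $X$ is
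Presburger.
\end{proof}

From now on $(K,\cL)$ is $p$-minimal. By Theorem \ref{thm:pres}, all
definable subsets of $\Gamma^k$ are Presburger.

\section{Families indexed by the value group}

In this section and the next one we suppose that $\Gamma=\Z$. The field
$K$ need not be complete. We first extend Lemma \ref{lem:semialg} to
families whose parameters lie in $\Z$.

\begin{proposition}\label{prop:gamma}
For definable $X\subset K\times\Z^k$ there are a finite set $C\subset K$
and $N\in\N$ such that every ball of $\cM(X)[N]$ meets $C$.
\end{proposition}

\begin{proof}
Lemmas \ref{lem:code} and \ref{lem:semialg} give the following statement.
\begin{quote}
$(*)$ For each definable set $\cS\subset\cM(X)$ of pairwise disjoint
balls, there are a finite set $C$ and $N\in\N$ such that, for each
$B\in\cS$, the ball $N$ levels above $B$ meets $C$.
\end{quote}
It follows that every ball contains a ball which is not mixed. Indeed,
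suppose that all balls inside $B(c,\gamma)$ are mixed. Let $\cS$ consist
of the balls of level $2j$ inside the sphere $v(x-c)=j$, for
$j\geq\max(\gamma,1)$. For large $j$ this sphere avoids $C$, and it
contains the ball $N$ levels above such a member of $\cS$. This
contradicts $(*)$.

Let $\cT$ be the tree of balls which contain mixed balls of arbitrarily
large level. Each ball of $\cT$ has a child in $\cT$. We claim that some
finite set meets all balls of $\cT$. Suppose that $\cT\neq\emptyset$, and
let $e(x)\in\Z\cup\{\infty\}$ be the supremum of the levels of the balls
of $\cT$ containing $x$. For $B\in\cT$, let $E_B$ be the set of finite
values of $e$ on $B$. By the first paragraph, applied to small balls of
$\cT$ inside $B$, the Presburger set $E_B$ is unbounded above. Let $d_B$
be its least eventual period. The set
\[
\{(d_B,d)\mid B\in\cT,\ d\geq1\text{ is an eventual period of }E_B\}
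\]
is definable, hence Presburger. So its fibers have a common eventual
period $d$. These fibers are the sets of positive multiples of the $d_B$,
so every $d_B$ divides $d$. Thus $e$ takes two finite values on $B$ which
differ by $d$. Each ball of $\cT$ is therefore mixed for one of the $2d$
semialgebraic sets $\{x\mid e(x)\equiv r\bmod2d\}$. As $\cT[N]=\cT$ for
all $N$, the claim follows from Lemma \ref{lem:semialg}.

A mixed ball outside $\cT$ contains a minimal mixed ball. Apply $(*)$ to
the set of minimal mixed balls, and add to $C$ the finite set of the
claim. Then $C$ and $N$ are as required.
\end{proof}

\section{Counting patterns}

We still suppose that $\Gamma=\Z$. The families in this section may have
any number of parameters. Parameters in $\Z$ are represented by elements
of $K$ with that valuation.

\begin{lemma}\label{lem:count}
Let $(\sim_m)_{m\geq1}$ be a definable family of equivalence relations on
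$K^n$, each with finitely many classes. There is a constant $Q$ such that
$\sim_m$ has at most $Q^m$ classes for all $m$.
\end{lemma}

\begin{proof}
Consider first one definable equivalence relation on $K$ with finitely
many classes. Its \emph{height} is the least $h\in\N$ with these two
properties:
\begin{itemize}
\item each class with nonempty interior contains a ball of level $h$
inside $B(0,-h)$;
\item the union of the other classes lies in $B(0,-h)$ and has at most
one point in each ball of level $h$.
\end{itemize}
The height exists because the classes are semialgebraic, and it is
definable in families. A relation of height $h$ has at most $2q^{2h}$
classes.

We use induction on $n$, the case $n=0$ being clear. For $s\in K^{n-1}$,
let $h(m,s)$ be the height of $\sim_m$ on the line $\{s\}\times K$. Put
$s\approx_ms'$ if the lines above $s$ and $s'$ meet the same classes of
$\sim_m$. By induction $\approx_m$ has at most $Q_1^m$ classes. Let
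$H(m)$ be the least integer such that each class of $\approx_m$ contains
an $s$ with $h(m,s)\leq H(m)$. The function $H$ is definable, so
$H(m)=O(m)$. The relation $\sim_m$ has at most $2q^{2H(m)}Q_1^m$ classes.
\end{proof}

If $A\subset R^r$ is a union of products of balls of some fixed level, we
write $\mu(A)$ for the proportion of $R^r$ that it occupies.

Consider a definable family of pairs $(A_s,k_s)$, where $k_s\in\N$ and
$A_s\subset R$ is a union of balls of level $k_s$. We call the family
\emph{sparse} if there are constants $c$ and $\theta<1$ such that
$\mu(A_s)\leq c\,\theta^{k_s}$ for all $s$. A member is
\emph{$(L,m)$-ramified} if, for each $i=1,\ldots,m$, the tree of balls
meeting $A_s$ has a branching level which lies in $[i,Li]$ and is smaller
than $k_s$. For a fixed integer $L$ this is a definable condition on
$(s,m)$.

\begin{proposition}\label{prop:sparse}
For each sparse family and each integer $L\geq1$, there is $m$ such that
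no member is $(L,m)$-ramified.
\end{proposition}

\begin{proof}
Suppose not. For $m\geq1$, let $S_m$ be the set of $s$ for which
$(A_s,k_s)$ is $(L,m)$-ramified and $k_s$ is minimal with this property.
Then $k_s>m$ on $S_m$. There are finitely many distinct sets $A_s$ with
$s\in S_m$, hence at most $Q^m$ by Lemma \ref{lem:count}. Fix $r$ with
$Q\theta^r<1$ and put $G_m=\bigcup_{s\in S_m}A_s^r\subset R^r$. Then
\begin{equation}\label{eq:small}
\mu(G_m)\leq c^r(Q\theta^r)^m\longrightarrow0.
\end{equation}
We will bound $\mu(G_m)$ from below.

Let $y\in R^i$ with $0\leq i\leq r$. Call $y$ \emph{persistent} if, for
infinitely many $m$, some $A_s$ with $s\in S_m$ contains all coordinates
of $y$. For $j\in\N$, define \emph{$(m,j)$-good} tuples by downward
induction on $i$. For $i=r$ they are the elements of $G_m$. For $i<r$,
the tuple $y$ is $(m,j)$-good if there is a ball of level $j$ in $R$ such
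that $(y,y')$ is $(m,j)$-good for all $y'$ in that ball. This is a
definable condition, and it is preserved when $j$ increases.

\medskip\noindent
\textbf{Claim.} \emph{A persistent tuple is $(m,j)$-good for some $j$ and
infinitely many $m$.}

\medskip\noindent
For $i=r$ this is the definition. Let $i<r$, assume the claim for $i+1$,
and fix a persistent $y\in R^i$. Let $U_m$ be the union of those $A_s$,
$s\in S_m$, which contain all coordinates of $y$. Let $W_{m,j}$ be the
set of $y'$ for which $(y,y')$ is $(m,j)$-good. These two families are
indexed by integers. So Proposition \ref{prop:gamma} gives a finite set
$C$ and $N\in\N$ such that no $U_m$ and no $W_{m,j}$ is mixed on a ball
lying $N$ levels below a ball that avoids $C$.

Put $j_0=(L+1)^{\#C}$. For $m\geq j_0$ and $s\in S_m$, the tree of balls
meeting $A_s$ has at least $\#C$ branching levels in $[1,j_0)$. So $A_s$
meets more than $\#C$ balls of level $j_0$, and one of these avoids $C$.
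There are finitely many balls of a given level in $R$. Hence there is a
ball $D\subset R$ of level $j_0+N$, lying inside a ball of level $j_0$
that avoids $C$, such that $D\subset U_m$ for infinitely many $m$.

Take $y'\in D$. Then $(y,y')$ is persistent, so $y'\in W_{m,j}$ for some
$j$ and infinitely many $m$. For these $m$ we have $D\subset W_{m,j}$.
Thus $y$ is $(m,\max(j,j_0+N))$-good, and the claim is proved.

\medskip
The empty tuple is persistent. If it is $(m,j)$-good, then
$\mu(G_m)\geq q^{-rj}$, as one sees by counting one coordinate at a time.
By the claim this holds for a fixed $j$ and infinitely many $m$, which
contradicts (\ref{eq:small}).
\end{proof}

The next result says that the mixed balls of a definable family are
always sparse. Its proof produces a sparse set from a dense pattern, by
recording where a given piece of the pattern recurs.

\begin{proposition}\label{prop:holes}
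Let $(Z_s)$ be a definable family of subsets of $K$. There is $h\geq1$
such that, for all $s$, every ball has a ball $h$ levels below it which
is not mixed for $Z_s$.
\end{proposition}

\begin{proof}
For $\kappa\in\Z$, let $\chi_{s,\kappa}(x)$ take one of three values,
according to whether $B(x,\kappa)$ is mixed for $Z_s$, contained in
$Z_s$, or disjoint from $Z_s$. For $j\geq1$, consider the functions
\[
R\ni y\mapsto\chi_{s,v(z)+j}(x+zy),
\]
for all $s$, $x\in K$ and $z\in K^\times$. They factor through
$R/\pi^jR$, so by Lemma \ref{lem:count} there are at most $Q^j$ of them.
Fix $\delta\in(0,1)$ with $(qQ)^\delta\leq q^{1/4}$, and an integer
$L_1\geq6/\delta$.

\medskip\noindent
\emph{Step 1: a sparse family.} Given $s$, $\kappa$, $j\geq1$ and
$x_0\in K$, let
\[
A=\{x\in K\mid\chi_{s,\kappa}(x+y)=\chi_{s,\kappa}(x_0+y)
\text{ for all }y\in B(0,\kappa-j)\}.
\]
Suppose that $B(x_0,\kappa-j)$ contains a ball of level $\kappa-1$ on
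which $\chi_{s,\kappa}$ is not constant. We call such a ball a
\emph{spot}. Let $\Sigma$ be the group of translations in the finite
$p$-group $B(0,\kappa-j)/B(0,\kappa)$ which preserve $\chi_{s,\kappa}$ on
$B(x_0,\kappa-j)$, and let $p^a$ be its index. Then $\Sigma$ contains the
image of $B(0,\kappa-j+av(p))$, but not that of $B(0,\kappa-1)$. Hence
$av(p)\geq j$.

Two points of $A$ in the same ball of level $\kappa-j$ differ by an
element of $\Sigma$. So $A$ occupies a proportion at most $p^{-j/v(p)}$
of each such ball. It follows that the pairs
\begin{equation}\label{eq:family}
\big(\{y\in R\mid x_1+zy\in A\},\ k\big),\qquad k=\kappa-v(z),\quad
j\leq k\leq L_1j,
\end{equation}
with $x_1\in K$, $z\in K^\times$ and all choices of $A$ as above, form a
sparse definable family.

\medskip\noindent
\emph{Step 2: a pattern which recurs often.} Suppose that the proposition
fails. For given $s$, let $H$ be the largest integer for which there is a
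ball $B$ such that all balls $H$ levels below $B$ are mixed. By Lemma
\ref{lem:semialg} such integers are bounded for each $s$. By assumption
we can choose $s$ with $H$ arbitrarily large. Put
$j=\lfloor\delta H\rfloor$.

For each of the $q^H$ balls $D$ lying $H$ levels below $B$, take the
first level at which $D$ contains a ball that is not mixed. By the
maximality of $H$, it is between $1$ and $H+1$ levels below $D$. So at
least $q^H/(H+1)$ of the balls $D$ give the same level $\kappa$. Each of
these contains a mixed ball of level $\kappa-1$ with a child that is not
mixed. Such a ball is a spot.

Call the balls of level $\kappa-j$ inside $B$ \emph{windows}. At least
$q^{H-j}/(H+1)$ windows contain a spot. Choose a point $x$ in each of
them. The functions $y\mapsto\chi_{s,\kappa}(x+\pi^{\kappa-j}y)$ on $R$
take at most $Q^j$ different forms. Hence some set $A$ as in Step 1 meets
at least
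\[
q^H(qQ)^{-j}/(H+1)\geq q^{H/2}
\]
windows, provided $H$ is large.

\medskip\noindent
\emph{Step 3: ramification.} For a ball $B'\subset B$ of level
$\gamma'\leq\kappa-j$, let $w(B')$ be the number of windows in $B'$ which
meet $A$. Choose $B'$ such that $w(B')q^{\gamma'/12}$ is maximal. The
windows lie at most $3H$ levels below $B$, so $w(B')\geq q^{H/4}$. In
particular they lie at least $H/4$ levels below $B'$.

Let $i\leq H/4$. By maximality, each ball $B''$ lying $i$ levels below
$B'$ has $w(B'')\leq w(B')q^{-i/12}$. So at least $q^{i/12}$ of these
balls meet $A$. By Lemma \ref{lem:tree}(i), the tree of balls meeting
$A\cap B'$ has at least $i/12$ branching levels in
$[\gamma',\gamma'+i)$. Applying this with $24i$ in place of $i$, we find
a branching level in $[\gamma'+i,\gamma'+24i)$ whenever
$1\leq i\leq H/96$.

Write $B'=x_1+zR$. For large $H$, the number $k=\kappa-\gamma'$ satisfies
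$j\leq k\leq2H+1\leq L_1j$. We have thus found a member of
(\ref{eq:family}) which is $(24,\lfloor H/96\rfloor)$-ramified. Since $H$
is arbitrarily large, this contradicts Proposition \ref{prop:sparse}.
\end{proof}

\section{The proofs of Theorems \ref{thm:main} and \ref{thm:prep}}

The value group is again arbitrary. We will prove the following statement
by induction on $n$.
\begin{quote}
$(\mathrm P_n)$ For all $k$, every definable family of subsets of
$\Gamma^k$ indexed by $K^n$ is uniformly Presburger.
\end{quote}
Taking fibers, we see that $(\mathrm P_n)$ also covers families indexed
by $K^n\times\Gamma^l$. The statement $(\mathrm P_0)$ holds by Theorem
\ref{thm:pres}.

\begin{proposition}\label{prop:bound}
Assume $(\mathrm P_n)$. Let $(Z_w)$ be a definable family of bounded
subsets of $K$, indexed by $K^n\times\Gamma^l$. There are $N,b\in\N$ such
that each tree $\cM(Z_w)[N]$ has at most $b$ branching levels.
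\end{proposition}

\begin{proof}
For $\nu\geq0$ in $\Gamma$, let $\Lambda(w,\nu)$ be the set of branching
levels of $\cM(Z_w)[\nu]$. It is bounded below, because $Z_w$ is bounded.
By $(\mathrm P_n)$ there are $b_0,d\in\N$ such that each $\Lambda(w,\nu)$
is a union of at most $b_0$ $d$-progressions.

\medskip\noindent
\textbf{Case 1: $\Gamma\neq\Z$.} For $\nu>\Z$, all sets $\Lambda(w,\nu)$
are finite by Lemma \ref{lem:semialg}. Consider the set of $\nu\geq0$
such that, for some $w$ and some $\alpha\in\Gamma$,
\[
\{\gamma\mid\alpha\leq\gamma\leq\alpha+\nu,\ \gamma\equiv\alpha\bmod d\}
\subset\Lambda(w,\nu).
\]
This set is definable and contained in $\Z$, so it is finite. Take
$N\in\N$ outside it. Then each $\Lambda(w,N)$ has at most $b_0(N+1)$
elements.

\medskip\noindent
\textbf{Case 2: $\Gamma=\Z$.} Suppose that the proposition fails. For
each $N$, choose $w_N$ such that $\Lambda(w_N,N)$ has at least $N$
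elements, and list them as $\gamma_{N,1}<\gamma_{N,2}<\cdots$. At most
$b_0$ of the gaps $\gamma_{N,i+1}-\gamma_{N,i}$ exceed $d$. Pass to a
subsequence along which, for each fixed $i$, the $i$-th gap is either
eventually larger than $d$ or eventually at most $d$. There is then an
$r$ such that the second alternative holds for all $i\geq r$.

Fix a large $k\in\N$. Take $N\geq k$ in the subsequence so large that the
gaps with index $r,\ldots,r+k$ exist and are at most $d$. Put $w=w_N$ and
$\gamma=\gamma_{N,r}$. By Lemma \ref{lem:tree}(i), the balls of level
$\gamma$ in $\cM(Z_w)[N]$ can be listed, with repetitions, as $x_i+zR$
for $i=1,\ldots,q^r$. Put
\[
A=\bigcup_{i=1}^{q^r}\{y\in R\mid B(x_i+zy,\,v(z)+k)\in\cM(Z_w)\}.
\]
If $0\leq j<k$ and $\gamma+j\in\Lambda(w,N)$, then $j$ is a branching
level of the tree of balls meeting $A$, since $N\geq k$. Hence $(A,k)$ is
$(d+1,k-d-1)$-ramified.

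On the other hand, the formula for $A$ defines a family with parameters
$w,x_i,z,k$. With $h$ as in Proposition \ref{prop:holes}, all members of
this family satisfy
\[
\mu(A)\leq q^r(1-q^{-h})^{\lfloor k/h\rfloor}.
\]
So the family is sparse. As $k$ is arbitrarily large, this contradicts
Proposition \ref{prop:sparse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prep}]
Assume $(\mathrm P_n)$, and let $X\subset K^n\times K\times\Gamma^k$ be
definable. We prove (i) and (ii) for $X$. Since (ii) for all such $X$ is
$(\mathrm P_{n+1})$, the theorem then follows by induction.

For $w=(s,\alpha,\beta)\in K^n\times\Gamma^2$, consider the balls of
$\cM(X_s)$ which lie in $B(0,\alpha)$ and have level at most $\beta$.
Each of them contains a minimal one. Apply Lemma \ref{lem:code} to these
minimal balls. We obtain a definable family of sets
$Z_w\subset B(0,\alpha)$ such that all the balls under consideration are
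mixed for $Z_w$. Let $N$ and $b$ be given by Proposition
\ref{prop:bound}. Any finite subset of $\cM(X_s)$ lies in $\cM(Z_w)$ for
suitable $\alpha,\beta$. Hence the tree
\[
\cT_s=\cM(X_s)[N]
\]
has at most $b$ branching levels, for every $s$. By Lemma
\ref{lem:tree}(ii), some set of at most $q^b$ points meets all balls of
$\cT_s$. This proves (i).

For (ii), let $e_s(x)$ be the largest level of a ball of $\cT_s$
containing $x$. We put $e_s(x)=\infty$ if these levels are unbounded
above, and $e_s(x)=-\infty$ if $\cT_s$ is empty. We claim that, for fixed
$s$ and $e$, the points $x$ with $e_s(x)=e$ give at most $M=q^{b+N+1}$
different sets $X_{s,x}$.
\begin{itemize}
\item If $e\in\Gamma$, these points lie in at most $q^b$ balls of level
$e$. The ball $B(x,e+1)$ is not in $\cT_s$, so $B(x,e+1+N)$ is not mixed.
\item If $e=\infty$, there are at most $q^b$ such points.
\item If $e=-\infty$, no ball is mixed, so $X_{s,x}$ does not depend on
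$x$.
\end{itemize}
This proves the claim. Now call $\gamma,\gamma'\in\Gamma^k$ equivalent if
\[
\gamma\in X_{s,x}\Longleftrightarrow\gamma'\in X_{s,x}
\qquad\text{for all $x$ with }e_s(x)=e.
\]
This relation has at most $2^M$ classes. As $s$ and $e$ vary, these
relations form a uniformly Presburger family, by $(\mathrm P_n)$. Each
$X_{s,x}$ is a union of classes of one of them. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X\subset K^n\times K$ be defined by an $\cL$-formula $\psi(s,x)$.
Take $b$ and $N$ as in Theorem \ref{thm:prep}(i), with $b\geq1$. Let $m$
be the order of $(R/\pi^{N+1}R)^\times$, so that every unit in $P_m$ lies
in $1+\pi^{N+1}R$.

Fix $s$ and a corresponding set $C$, which we may take nonempty. Let $c$
run over $C$, and let $\lambda$ run over representatives of the finite
group $K^\times/P_m$. Let $Y_{c,\lambda}$ be the set of values $v(x-c)$,
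taken over those $x\in X_s$ for which $x-c\in\lambda P_m$ and $c$ is a
point of $C$ nearest to $x$.

For such an $x$, the ball $B(x,v(x-c)+1)$ avoids $C$. If
$x'-c\in\lambda P_m$ and $v(x'-c)=v(x-c)$, then $x'\in B(x,v(x-c)+1+N)$
by the choice of $m$, and so $x'\in X_s$. Therefore
\[
X_s=(X_s\cap C)\cup\bigcup_{c,\lambda}
\{x\mid x-c\in\lambda P_m,\ v(x-c)\in Y_{c,\lambda}\}.
\]
The sets $Y_{c,\lambda}$ belong to one definable family, indexed by $s$,
$\lambda$ and an enumeration of $C$. By Theorem \ref{thm:prep}(ii) this
family is uniformly Presburger.

Presburger conditions on valuations can be expressed in the language of
rings. So there is a ring formula $\varphi(z,x)$ such that
\[
(K,\cL)\models\forall s\,\exists z\,\forall x\,
\big(\psi(s,x)\leftrightarrow\varphi(z,x)\big).
\]
This sentence holds in every model of $\mathrm{Th}(K,\cL)$. Since $\psi$
is arbitrary, every model is $p$-minimal.
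\end{proof}

\section{Cell decomposition}

\begin{proof}[Proof of Corollary \ref{cor:cell}]
After partitioning $X$, each $f_j$ is either zero or nowhere zero. In the
first case take $\delta_j=0$. So suppose that no $f_j$ vanishes, and
apply Theorem \ref{thm:prep}(i) to the graph of
$(v(f_1),\ldots,v(f_r))$. Using Skolem functions, we can take
$C=\{c_1(s),\ldots,c_b(s)\}$ with definable $c_i$. The points with
$x\in C$ give sets of the required form with $\lambda=0$.

Let $m$ be as in the previous proof. Partition the other points of $X$
according to the least $i$ such that $c_i(s)$ is nearest to $x$, and
according to the coset $\lambda P_m$ of $x-c_i(s)$. Within this coset,
membership in the piece and the values $v(f_j)$ depend only on $s$ and on
$\gamma=v(x-c_i(s))$. By Theorem \ref{thm:prep}(ii), the graphs of the
partial maps $\gamma\mapsto(v(f_j))_j$ are defined by one Presburger
formula. Its parameters can be chosen definably in $s$.

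Apply Presburger cell decomposition to this formula. On each resulting
piece, $\gamma$ runs over a progression whose finite endpoints are
definable functions of $s$. Each $v(f_j)$ is linear in $\gamma$, with
fixed slope and with constant term definable in $s$. By Skolem functions,
every definable map from a subset of $K^n$ to $\Gamma$ is the valuation
of a definable map to $K^\times$. Replacing $m$ by a multiple and
refining the cosets absorbs the congruences and the denominators of the
slopes.
\end{proof}

\section*{Some remarks}

By \cite{DvdD}, the subanalytic structure on $\Q_p$ is $p$-minimal and
has definable Skolem functions. Theorem \ref{thm:main} thus recovers
Theorem B of \cite{vdDHM}, and Corollary \ref{cor:cell} recovers the
subanalytic cell decomposition of \cite[Ch.~5]{C}, without any analysis
in nonstandard models.

More generally, the results on P-minimal fields now apply to every
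expansion of $\Q_p$ whose definable subsets of the line are
semialgebraic. Examples are the dimension theory of \cite{HM} and the
rationality of Poincar\'e series of \cite{CL}.

Theorems \ref{thm:main} and \ref{thm:prep} do not need Skolem functions.
They cannot be dropped from Corollary \ref{cor:cell}, by \cite{Mou} and
the example of \cite{CN}.

\section*{History}

Local periodicity, and the recovery of a set from its differences, go
back to Muchnik \cite{Mu} and to Michaux and Villemaire \cite{MV}, who
worked in $\N^n$. The form of Theorem \ref{thm:prep}(i) is modeled on
preparation in Hensel minimality \cite{CHR}. The choice of the ball $B'$
in Proposition \ref{prop:holes} is a standard device for trees, found in
the work of Furstenberg \cite{F}. Over the real field, a link between
tameness and the growth of covering numbers was established by Hieronymi
and Miller \cite{HiM}.

\end{document}
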